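# Boundary measurements determine a generically anisotropic elastic medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the dynamic Dirichlet-to-Neumann map determines the density and all 21 components of a smooth three-dimensional stiffness tensor, with no gauge freedom. One medium must have a simple, convexly foliated qP mode and take values outside a fixed algebraic hypersurface. The competing medium is arbitrary. Given its boundary values, the density-normalized stiffness tensor is already determined by qP lens data, locally and globally.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded smooth domain. A *stiffness tensor* is a symmetric bilinear form on symmetric $3\times3$ matrices. A *medium* consists of a positive definite stiffness tensor $c$ and a density $\rho>0$, both smooth on $\bar\Omega$. Its waves satisfy
$$\rho\,\partial_t^2u_i=\partial_j(c_{ijkl}\partial_lu_k).$$
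The Dirichlet-to-Neumann map $\Lambda_{c,\rho}$ sends the displacement on $(0,\infty)\times\partial\Omega$ of a wave initially at rest to its traction.

Put $a=c/\rho$ and $\xi\odot q=\frac12(\xi q^T+q\xi^T)$. Define the symmetric matrix $\Gamma_a$ by
$$F_a(\xi,q)=a(\xi\odot q,\xi\odot q)=q\cdot\Gamma_a(\xi)q .$$
Call $a$ *admissible* if it is positive definite and the largest eigenvalue $G_a(\xi)$ of $\Gamma_a(\xi)$ is simple for all real $\xi\ne0$. This open condition holds near every positive isotropic tensor. It makes $G_a=\max_{|q|=1}F_a(\cdot,q)$ smooth with positive Hessian.

The *qP rays* are the trajectories of the Hamiltonian flow $\Phi_t$ of $G_a/2$ on $\{G_a=1\}$. Convexity always refers to the rays of $a$. A function is *strictly convex* if its second derivative along rays is positive. A *maximal ray* is a nonconstant ray in $\bar\Omega$ with both ends on $\partial\Omega$.

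### Known results

It is conjectured that $\Lambda_{c,\rho}$ determines generic $c$ and $\rho$ in $\Omega$; see [IS] and the introduction of [ISSW]. The best previous results known to me are these.

- **Isotropic media** are determined under geometric hypotheses (Rachele [R], Stefanov–Uhlmann–Vasy [SUV], Zhai [Zh]).
- **Transversely isotropic media.** Travel times determine some of the parameters when the others are known or constrained (de Hoop–Uhlmann–Vasy [HUV], Zou [Z1, Z2]).
- **Piecewise constant media** with general anisotropy, and certain piecewise analytic media with symmetries, are determined [HNZ, CNO].
- **Slowness surfaces.** For a generic constant tensor, a patch of the slowness surface determines the whole surface [HILV].
- **Planar media** with elliptic anisotropy are treated in [ISaS].
- **General smooth media.** Ilmavirta–Salo–Schlüter–Windisch [ISSW] determine the boundary values of $(c,\rho)$, for generic pairs of media.

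I know of no earlier interior uniqueness theorem for smooth, fully anisotropic media.

### New results

There is a nonzero polynomial $\Delta$ on the 21-dimensional space of stiffness tensors for which the following two theorems hold.

**Theorem 1.** *Let $(c,\rho)$ be a medium such that $a=c/\rho$ is admissible and $\Delta(a)\neq0$ on $\bar\Omega$. Assume that $\partial\Omega$ is strictly convex and that $\bar\Omega$ carries a smooth strictly convex function. If $(\tilde c,\tilde\rho)$ is any medium with $\Lambda_{\tilde c,\tilde\rho}=\Lambda_{c,\rho}$, then $\tilde c=c$ and $\tilde\rho=\rho$.*

**Theorem 2.** *Let $a,\tilde a$ be smooth admissible fields on $\bar\Omega$, let $\psi\in C^\infty(\bar\Omega)$, and put $O=\{\psi>0\}$. Assume that:*

- *on $O$, the function $\psi$ is strictly convex and $\Delta(a)\ne0$;*
- *on $O\cap\partial\Omega$, the boundary is strictly convex and $a=\tilde a$;*
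- *for each maximal $a$-ray in $O$, the $\tilde a$-ray with the same initial covector has the same exit time, point and covector.*

*Then $a=\tilde a$ in $O$.*

The set $O$ can be an arbitrarily small neighbourhood of a strictly convex boundary point $p$: take $\psi=\delta-d+Cd^2-\varepsilon|x-p|^2$ near $p$, where $d$ is the distance to $\partial\Omega$. If the boundary is strictly convex there for both fields, the lens data are obtained by differentiating the boundary travel times [Z1, §3.2].

Theorem 1 applies, for example, in a ball whenever $a$ is $C^1$-close to a generic admissible constant tensor, with $\rho$ arbitrary. Some genericity is necessary in Theorem 2, since isotropic qP rays see only one of the two wave speeds.

**Scope.** Theorem 1 proves the conjecture in dimension three for admissible, convexly foliated media, with "generic" understood pointwise. The fields avoiding $\{\Delta=0\}$ form an open set, but I do not claim that it is dense. The polynomial $\Delta$ is not computed.

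### Method

Following Zou [Z1], we pseudolinearize in the material parameters, using the identity of Stefanov–Uhlmann [SU]. In [Z1], where the resulting normal operator is not elliptic, later terms of its stationary phase expansion supply the missing information, because they contain angular derivatives of the weight. Derivatives are lost, and small support absorbs the error.

Zou needs one extra term. Here the rays tangent to a convex surface typically see only one combination of 21 unknowns at leading order. Section 2 therefore differentiates the data to arbitrary finite order, which likewise produces angular derivatives of the weight. It also uses the exponential weight and layer stripping of Uhlmann–Vasy [UV], and it goes beyond the invertible weights of [PSUZ].

Section 3 verifies the resulting finite-type condition by algebraic geometry, a viewpoint on slowness surfaces taken from [HILV]. Sections 4 and 5 prove the theorems.

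## 2. Ray transforms with weights of finite type

Let $z=(z_1,z')$ be coordinates near $0\in\mathbb R^3$ such that $-z_1$ is strictly convex. Call a vector *horizontal* if its first component vanishes. Let $\gamma_{y,\theta}$ be the ray through the *apex* $y$ in direction $(0,\cos\theta,\sin\theta)$. By the Morse lemma we can parametrize it as
$$\gamma_{y,\theta}(t)=(y_1-t^2,\;Y(y,\theta,t)),\qquad |t|\le t_0 .$$
For smooth rectangular matrices $W_\alpha$ and $\mathbb C^N$-valued $u$, set
$$Ju(y,\theta)=\int_{-t_0}^{t_0}\sum_{|\alpha|\le m}W_\alpha(y,\theta,t)\,(\partial^\alpha u)(\gamma_{y,\theta}(t))\,dt .$$

Near $y=0$, $t=0$, the variables $(y,\theta,t)$ are coordinates for the pair consisting of the point $\gamma(t)$ and the direction of $v=\dot\gamma(t)$. Over the point $0$ we thus obtain
$$W(v,\zeta)=\sum_{|\alpha|=m}W_\alpha\,\zeta^\alpha ,$$
homogeneous of degree zero in $v$. Dot products are complex bilinear throughout. Our hypothesis is:

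**(F)** For every real horizontal $v_0\ne0$, every $\zeta\in\mathbb C^3\setminus0$ with $\zeta\cdot v_0=0$, and every $b\in\mathbb C^N\setminus0$, the Taylor series of $v\mapsto W(v,\zeta)b$ at $v_0$ has nonzero restriction to the complex plane $\zeta\cdot v=0$.

**Theorem 3.** *Assume (F). Let $u\in W^{m,\infty}$ near $0$ be supported in $\{z_1\ge\varepsilon|z|^2\}$, with $\varepsilon>0$. Suppose that for each $\theta$, $Ju(y,\theta)=0$ for almost every $y$ in a fixed neighbourhood of $0$. Then $u=0$ near $0$.*

**Proof.** Cut off the $W_\alpha$ to a small fixed neighbourhood of $y=0$, $t=0$. For small $d>0$, multiply $u$ by a function of $z_1$ equal to $1$ for $z_1\le d$ and to $0$ for $z_1\ge2d$. Now $u$ is supported in $|z|\le\delta:=(2d/\varepsilon)^{1/2}$.

A ray with $y_1<d$ stays in $z_1<d$, and meets the original support only where $|y|+|t|=O(\sqrt d)$. So for small $d$, after both cutoffs, $Ju$ is bounded, compactly supported, and zero for $y_1<d$.

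Put $f=(\partial^\alpha u)_{|\alpha|\le m}$. For $\zeta=(\sigma,i\eta)$ with $\operatorname{Re}\sigma=\tau$ and $\eta\in\mathbb R^2$, write
$$\hat f(\zeta)=\int e^{-\zeta\cdot z}f\,dz=(\zeta^\alpha\hat u(\zeta))_{|\alpha|\le m}.$$
The components with $|\alpha|<m$ are $O(\tau^{-1})|\hat f(\zeta)|$.

*Claim.* There are $K,\tau_0,c_0>0$, independent of $d$, and smooth matrices $M_\zeta(z)$ for $\tau\ge\tau_0$, such that:

1. $M_\zeta$ and each of its $z$-derivatives are bounded independently of $\zeta$ and $d$;
2. $|M_\zeta(0)\hat f(\zeta)|\ge c_0|\hat f(\zeta)|$;
3. $|\widehat{M_\zeta f}(\zeta)|\le C_d|\zeta|^Ke^{-d\tau}$.

*Case I: $|\eta|^2\ge R|\sigma|$, with $R$ large.* Let $e=\eta/|\eta|$. Let $\chi(\theta)$ be a cutoff to a small arc of fixed length, equal to $1$ near a direction perpendicular to $e$. For small $\lambda$ put
$$I(\lambda)=\iint e^{-\zeta\cdot\gamma_{y,\theta}(\lambda)}\chi(\theta)\,Ju(y,\theta)\,dy\,d\theta .$$
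Then $|I^{(k)}(0)|\le C_{d,k}|\zeta|^ke^{-d\tau}$. Insert the definition of $J$, and change variables from $(y,t,\theta)$ to
$$z=\gamma_{y,\theta}(t),\qquad T=t-\lambda,\qquad \vartheta=e\cdot\frac{Y(y,\theta,t)-Y(y,\theta,\lambda)}{t-\lambda}.$$
This is a diffeomorphism on the support of the cutoffs. Indeed, at $t=\lambda=0$ we have $z=y$, and $\vartheta$ is a positive multiple of $e\cdot(\cos\theta,\sin\theta)$. We obtain $I(\lambda)=\widehat{B_\lambda f}(\zeta)$, where
$$B_\lambda(z)=\iint e^{-\sigma T^2-2\sigma\lambda T+i|\eta|T\vartheta}A(z,\lambda,T,\vartheta)\,dT\,d\vartheta .$$
The amplitude $A$ is $\chi\,(W_\alpha)_\alpha$ times a positive Jacobian. It is smooth and compactly supported in $(z,T,\vartheta)$, uniformly in $e$ and $\lambda$.

Let $\check A(z,\lambda,T,s)=\int e^{is\vartheta}A\,d\vartheta$, so that $s\check A=(i\partial_\vartheta A)^\vee$. Put
$$D=|\zeta|^{-1}\bigl(|\eta|\,\partial_\lambda-2i\sigma\,\partial_\vartheta\bigr).$$
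Substituting $T=s/|\eta|$ and differentiating gives the exact formula
$$M^{(k)}(z):=\frac{|\eta|^{k+1}}{2\pi|\zeta|^k}\,\partial_\lambda^kB_\lambda\big|_{\lambda=0}
=\frac1{2\pi}\int e^{-\sigma s^2/|\eta|^2}(D^kA)^\vee\Bigl(z,0,\frac s{|\eta|},s\Bigr)ds .$$
The amplitude decays rapidly in its last argument. The exponential has modulus at most $1$ and differs from $1$ by at most $s^2/R$. Thus $M^{(k)}$ satisfies (1) and (3), and
$$M^{(k)}(0)=D^kA(0,0,0,0)+O\bigl(R^{-1}+\tau^{-1/2}\bigr).\tag{2.1}$$

At $z=0$, $T=0$, the pair $(\lambda,\vartheta)$ is a coordinate system for the direction of $v=\dot\gamma(\lambda)$, and
$$\zeta\cdot v=-2\sigma\lambda+i|\eta|\vartheta .$$
So $D$ is a nonzero constant vector field along the complex line $\zeta\cdot v=0$. By (F), the linear maps
$$b\mapsto \sum_{|\alpha|=m}D^kA_\alpha(0)\,(\zeta/|\zeta|)^\alpha b,\qquad k=0,1,2,\dots$$
have no common kernel. This holds on the entire compact set of parameters $(\sigma/|\zeta|,|\eta|/|\zeta|,e)$, including its limit points. Hence finitely many $k$ suffice, with a uniform lower bound. Stack the corresponding $M^{(k)}$ to form $M_\zeta$. For large $R$ and $\tau_0$, (2.1) gives (2). Fix this $R$.

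*Case II: $|\eta|^2\le R|\sigma|$.* By (F) with $\zeta=e_1$, there are finitely many horizontal directions $v_j$, with angles $\theta_j$, such that the $W(v_j,e_1)$ have no common kernel. Put $h=|\sigma|^{-1/2}$. In the integral
$$h^{-1}\int e^{-\zeta\cdot y}Ju(y,\theta_j)\,dy=O(|\zeta|^{1/2}e^{-d\tau}),$$
substitute $z=\gamma(t)$ and $t=hs$. It becomes $\widehat{M^{(j)}f}(\zeta)$, where
$$M^{(j)}(z)=\int e^{-\hat\sigma s^2}g(z,s)\,ds,\qquad g=e^{is\,h\eta\cdot V_j(z,hs)}A_j(z,hs).$$
Here $\hat\sigma=\sigma/|\sigma|$, $V_j=(Y-y')/t$ is real and smooth, and $A_j$ is $(W_\alpha)_\alpha$ times a positive Jacobian.

Since $|h\eta|\le\sqrt R$, we have $|\partial_s^k\partial_z^\beta g|\le C_{k\beta}(1+|s|)^{|\beta|}$. For $|s|\geq1$, integrate by parts repeatedly using $e^{-\hat\sigma s^2}=(-2\hat\sigma s)^{-1}\partial_se^{-\hat\sigma s^2}$. This proves (1). By dominated convergence it also gives, uniformly as $h\to0$,
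$$M^{(j)}(0)=(\pi/\hat\sigma)^{1/2}\,e^{-(h\eta\cdot V_j(0,0))^2/4\hat\sigma}A_j(0,0)+o(1).$$
The scalar factor is bounded away from zero, and $\zeta/\sigma\to e_1$ as $\tau\to\infty$. Stacking the $M^{(j)}$ gives (2). The claim is proved.

*Conclusion.* Let $\mu(\tau)=\sup_{\zeta}|\zeta|^{-K}|\hat f(\zeta)|<\infty$, the supremum being over the above $\zeta$ with $\operatorname{Re}\sigma=\tau$. Choose $\chi_0\in C_c^\infty$ equal to $1$ on the unit ball, and put $E=\chi_0(z/\delta)(M_\zeta(z)-M_\zeta(0))$.

By (1), $E(\delta\,\cdot)$ is $O(\delta)$ in every $C^k$ norm. Its ordinary Fourier transform therefore satisfies
$$\int|\mathcal FE(k)|\,(1+\delta|k|)^K\,dk\le C\delta .$$
For $\tau\ge1/\delta$ we have $|\zeta-ik|\le|\zeta|(1+\delta|k|)$. The convolution formula gives $|\widehat{Ef}(\zeta)|\le C\delta|\zeta|^K\mu(\tau)$. With (2) and (3),
$$c_0\,\mu(\tau)\le C\delta\,\mu(\tau)+C_de^{-d\tau}.$$
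Fix $d$ so small that $C\delta<c_0/2$. Then $|\hat f(\zeta)|\le C|\zeta|^Ke^{-d\tau}$ for all large $\tau$.

A test function $g$ supported in $z_1\le d'<d$ satisfies $|\hat g(-\zeta)|\le C_n|\zeta|^{-n}e^{d'\tau}$ for every $n$. Parseval's formula, with $\tau\to\infty$, yields $\int fg=0$. So $u=0$ for $z_1<d$. ∎

## 3. Polar curves of a generic slowness surface

In this section everything is complex, and "generic" means on a nonempty Zariski open set.

The map $a\mapsto F_a$ identifies stiffness tensors with biquadratic forms satisfying $F(\xi,q)=F(q,\xi)$. Indeed, both spaces have dimension 21, and the matrices $\xi\odot q$ fill the irreducible cubic $\det=0$, which lies on no quadric.

Let $P(\xi,\mu)=\det(\Gamma_a(\xi)-\mu)$. A simple eigenvalue has a local holomorphic branch $G(\xi)$. Its eigenvector $q(\xi)$, normalized by $q\cdot q=1$, is unique up to sign. Write $\partial_\zeta=\zeta\cdot\partial_\xi$ and $q'=\partial_\zeta q$, and define
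$$w_a(\xi,\zeta)=a(\zeta\odot q,\zeta\odot q)+a(\xi\odot q',\zeta\odot q)-a(\zeta\odot q',\xi\odot q).\tag{3.1}$$
Let $\mathcal C_\zeta=\{P=\partial_\zeta P=0\}\subset\mathbb C^4$, and let $\mathcal C_\zeta^\circ$ be its part where $\mu$ is simple. Locally $\mathcal C^\circ_\zeta$ is given by $\mu=G$, $\partial_\zeta G=0$.

**Proposition 4.** *For generic $a$ and every $\zeta\ne0$:*

- **(R0)** *$\mathcal C_\zeta$ is an irreducible surface and $\mathcal C_\zeta^\circ\neq\emptyset$;*
- **(R1)** *for every tensor $b\ne0$, $F_b(\xi,q)$ is not identically zero on $\mathcal C_\zeta^\circ$;*
- **(R2)** *$w_a(\xi,\zeta)$ is not identically zero on $\mathcal C_\zeta^\circ$.*

By (R0), these functions then vanish on no nonempty open piece of $\mathcal C^\circ_\zeta$.

The difficulty is that every $\zeta$ must be treated. We degenerate to the tensor
$$a_*(e,e')=2\operatorname{tr}(ee')-\operatorname{tr}e\operatorname{tr}e',\qquad \Gamma_{a_*}(\xi)=(\xi\cdot\xi)I .$$
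For $\epsilon\neq0$, the tensor $a_\epsilon=a_*+\epsilon a$ has the same eigenvectors as $a$. It therefore has the same eigenvector surface
$$S=\{(\xi,q)\in\mathbb P^2\times\mathbb P^2:\ \Gamma_a(\xi)q\times q=0\}.$$
Using $q\cdot q'=0$ in (3.1) gives
$$w_{a_\epsilon}=w_*+\epsilon w_a,\qquad w_*=\zeta\cdot\zeta-2(\zeta\times\xi)\cdot(q\times q').\tag{3.2}$$

**Lemma 5.** *A generic $a$ has the following properties.*

**(a)** *$S$ is a smooth irreducible surface with $H^1(\mathcal O_S)=0$, and $R=S\cap\{q\cdot q=0\}$ is a smooth irreducible curve. The sections of $\mathcal O_S(1,0)$ are the linear forms in $\xi$. No nonzero form of bidegree $(1,2)$ vanishes on $S$. The forms of bidegree $(2,2)$ vanishing on $S$ are $Aq\cdot\Gamma_a(\xi)q$ with $A$ antisymmetric.*

**(b)** *The restriction of $P$ to $\Pi\times\mathbb C$ is irreducible for every plane $\Pi\subset\mathbb C^3$ through $0$.*

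**(c)** *For $\zeta\ne0$, no branch of $\partial_\zeta G$ vanishes identically on such a plane.*

**(d)** *For $\zeta\ne0$, no branch of $w_*(\cdot,\zeta)$ vanishes identically on $\zeta^\perp$.*

**(e)** *If a matrix $N$ satisfies $(N\xi\cdot\partial_\xi-Nq\cdot\partial_q)F_a=0$, then $N$ is scalar.*

**Proof.** (a) $S$ is the zero scheme of the section $\Gamma_a(\xi)q \bmod q$ of $\mathcal O(2)\boxtimes T_{\mathbb P^2}$. These sections generate the bundle: for $\xi,q\neq0$, if $a(\xi\odot p,\xi\odot q)=0$ for all $a$, then $p=0$. By Bertini's theorem, $S$ and $R$ are generically smooth of dimensions 2 and 1. The Koszul resolution is
$$0\to\mathcal O(-4,-3)\to\mathcal O(-2)\boxtimes\Omega^1\to\mathcal I_S\to0 .$$

Twist by $(0,0)$, $(1,0)$, $(0,-2)$ or $(1,2)$. The middle term is then acyclic, and the left term has no cohomology below degree 4. So for these twists $H^0$ and $H^1$ are the same on $S$ as on $\mathbb P^2\times\mathbb P^2$. In particular $S$ is connected, and $H^1(\mathcal O_S(-R))=0$ shows that $R$ is connected.

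After twisting by $(2,2)$ the left term is acyclic, and $H^0(\Omega^1(2))$ consists of the forms $Aq\cdot dq$. This proves (a).

(b) Fix $\Pi$. Symmetric $3\times3$ matrices of quadratic forms on $\Pi$ form a space of dimension 18. We claim that those with identically zero determinant form a set of dimension at most 11.

Such a matrix $M$ has a primitive polynomial kernel vector $q$ of degree at most 2. For generic rank two this follows from $\operatorname{adj}M=g\,qq^T$, with $g$ a polynomial. For lower rank, $M=g\,pp^T$ with $\deg p\le1$, and $q$ can be taken constant.

Write $\mathcal O^3/q=\mathcal O(i)\oplus\mathcal O(j)$ on $\mathbb P^1$. Then $M$ is a section of $\mathcal O(2-2i)\oplus\mathcal O(2-i-j)\oplus\mathcal O(2-2j)$. The claim follows from this count:

| $(i,j)$ | $(0,0)$ | $(0,1)$ | $(1,1)$ | $(0,2)$ |
|---|---|---|---|---|
| parameters for $q$ | 2 | 5 | 8 | 7 |
| parameters for $M$, given $q$ | 9 | 6 | 3 | 4 |

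A reducible characteristic polynomial has a root that is a quadratic form. So the matrices with reducible characteristic polynomial form a set of dimension at most 14.

The restrictions $F_a|_{\Pi\times\mathbb C^3}$ are exactly the biquadratic forms that are symmetric on $\Pi\times\Pi$. They form a 15-dimensional space, which contains $m(\xi)\,q\cdot q$ only when $m$ is proportional to $\xi\cdot\xi$. Hence $(a,m)\mapsto\Gamma_a|_\Pi+mI$ has rank 17.

Reducibility is independent of $m$, so it has codimension at least 3 in $a$. Planes depend on two parameters, and (b) follows.

*Preparation for (c) and (d).* By (b), the three eigenbranches over $\Pi=\ell^\perp$ are analytic continuations of one another. An algebraic identity valid on one is valid on all three. Their eigenvectors $q_1,q_2,q_3$ form an orthonormal basis.

For a symmetric matrix $Q$, let $b_Q$ be the tensor with $F_{b_Q}=(\ell\cdot\xi)(\ell\cdot q)(Q\xi\cdot q)$. On $\Pi$, adding $b_Q$ to $a$ preserves $\Gamma$ and adds $(\ell\cdot\zeta)\,\ell\odot Q\xi$ to $\partial_\zeta\Gamma$. We use the following fact.

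$(*)$ If a diagonal entry $(\ell\cdot q_i)(Q\xi\cdot q_i)$ vanishes identically on $\Pi$, then $Q\in\mathbb C\,\ell\ell^T$.

Indeed, one of the two factors vanishes on all three branches. As $\ell\ne0$, this gives $Q|_\Pi=0$.

(c) If $\zeta\in\Pi$, a branch with $\partial_\zeta G=0$ is a multiple of the square of a linear form, by homogeneity. This contradicts (b).

If $\zeta\notin\Pi$, the condition says that $q_i\cdot\partial_\zeta\Gamma\,q_i=0$. By $(*)$ it holds on at most a line in each six-dimensional family $\{a+b_Q\}$. So it has codimension at least 5, whereas $(\Pi,[\zeta])$ depends on four parameters.

(d) Write $\partial_\zeta q_i=\omega\times q_i$ and $n=\zeta\times\xi$, with components $\omega_i,n_i$ in the eigenbasis. Since $q_i\times\partial_\zeta q_i=\omega-\omega_iq_i$, the vanishing of $w_*$ on all three branches means
$$n_i\omega_i=\tfrac14\,\zeta\cdot\zeta,\qquad i=1,2,3 .$$
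No $n_i$ vanishes identically, for then all would.

If $\zeta\cdot\zeta=0$, then $\zeta\in\Pi=\zeta^\perp$ and $\omega=0$. By homogeneity the eigenvectors are constant on $\Pi$, which contradicts (b).

Now let $\zeta\cdot\zeta\ne0$, and suppose both $a$ and $a+b_Q$ satisfy the equations. They have the same $\omega$. Since $q_j\cdot\partial_\zeta\Gamma\,q_i=(G_i-G_j)\,q_j\cdot\partial_\zeta q_i$ for $i\ne j$, the matrix $\ell\odot Q\xi$ is diagonal in the eigenbasis. It has rank at most two, so $(*)$ applies. The condition again has codimension at least 5, whereas $[\zeta]$ depends on two parameters.

(e) Scalars always solve the equation, so this is a maximal rank condition and one example suffices. For $F=(\xi\cdot\xi)(q\cdot q)+(\xi\cdot q)^2$ the equation is
$$(N\xi\cdot\xi)(q\cdot q)-(\xi\cdot\xi)(Nq\cdot q)+(\xi\cdot q)(N\xi\cdot q-\xi\cdot Nq)=0 .$$
Real orthonormal pairs $\xi,q$ show that the symmetric part of $N$ is scalar. The last term then shows that $N$ is symmetric. ∎

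**Proof of Proposition 4.** Fix $a$ in the open set of Lemma 5. The properties in that lemma are invariant under scaling, and $a+sa_*$ lies in the open set for all but finitely many $s$. So $a_\epsilon$ has these properties for small $\epsilon\ne0$. We show that it also satisfies (R0)–(R2) for small $\epsilon\neq0$.

Call a curve in $S$ *vertical* if it projects to a point of $\mathbb P^2_\xi$. There are finitely many. Let $C_{\epsilon,\zeta}$ be the divisor on $S$ of
$$\partial_\zeta F_{a_\epsilon}=2(\zeta\cdot\xi)(q\cdot q)+\epsilon\,\partial_\zeta F_a .$$
Thus $C_{0,\zeta}=H_\zeta+R$, where $H_\zeta$ is the divisor of $\zeta\cdot\xi$.

*For small $\epsilon\ne0$ and all $\zeta$, the divisor $C_{\epsilon,\zeta}$ has only one nonvertical component, and its multiplicity is one.* Suppose not. Then there are $\epsilon_n\to0$, $[\zeta_n]\to[\zeta]$ and decompositions $C_{\epsilon_n,\zeta_n}=A_n+B_n$ into effective divisors, each with a nonvertical component.

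Effective divisors of bounded degree lie in finitely many algebraic equivalence classes. Since $H^1(\mathcal O_S)=0$, these are linear equivalence classes. After passing to a subsequence, $A_n\to A$ and $B_n\to B$ in fixed linear systems, and $A+B=H_\zeta+R$.

As $R$ is irreducible, we may assume $R\le B$, so that $A\le H_\zeta$. Then $A_n+(H_\zeta-A)$ is an effective divisor of class $(1,0)$. By (a) it is the divisor of a linear form in $\xi$. So a nonvertical component of $C_{\epsilon_n,\zeta_n}$ lies over a line. This contradicts (c) for $a_{\epsilon_n}$.

*(R0).* Where $\Gamma-\mu$ has corank one, its adjugate is a nonzero multiple of $qq^T$. There $\partial_\zeta P=0$ is equivalent to $\partial_\zeta F=0$. Higher corank occurs over finitely many $[\xi]$, and every component of $\mathcal C_\zeta$ has dimension at least two. So $\mathcal C_\zeta$ is an irreducible surface. That $\mathcal C_\zeta^\circ\ne\emptyset$ is shown next.

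*(R2).* Let $\epsilon_n\to0$ and $\zeta_n\to\zeta\ne0$. By (d), there are $\xi\in\zeta^\perp$ and a simple branch $G$ for $a$ with $w_*(\xi,\zeta)\ne0$. The implicit function theorem gives $\xi_n\to\xi$ with $2\zeta_n\cdot\xi_n+\epsilon_n\partial_{\zeta_n}G(\xi_n)=0$. These define points of $\mathcal C^\circ_{\zeta_n}$ for $a_{\epsilon_n}$. By (3.2), $w_{a_{\epsilon_n}}\neq0$ there for large $n$. Compactness of the set of $[\zeta]$ gives (R2) for all small $\epsilon\ne0$.

*(R1).* Write $F=F_{a_\epsilon}$, and suppose $F_b$ vanishes on $\mathcal C_\zeta^\circ$. Then $F_b/\partial_\zeta F$ is a rational section of $\mathcal O_S(1,0)$ with poles only on vertical curves. These curves become points in the Stein factorization of $S\to\mathbb P^2_\xi$, which is a normal surface. Hence there are no poles, and the section is a linear form $m\cdot\xi$. By (a),
$$F_b=(M\xi\cdot\partial_\xi+Aq\cdot\partial_q)F,\qquad M=\zeta m^T,\quad A^T=-A .$$

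Exchange $\xi$ and $q$ and subtract. By (e), $M=A+\kappa I$ for a scalar $\kappa$. The eigenvalues of this matrix have the form $\kappa,\kappa\pm\lambda$, and at least two of them vanish. So $\kappa=0$. An antisymmetric matrix of rank at most one is zero. Thus $M=A=0$ and $b=0$.

*Genericity.* The set of tensors satisfying (R0)–(R2) for all $\zeta$ is constructible. This follows from Chevalley's theorem and the constructibility of fibre dimension and geometric irreducibility (EGA IV, 9.7.7). If this set contained no nonempty Zariski open set, its complement would contain one. For generic $a$, the complement would then contain $a+sa_*$ for all but finitely many $s$. This contradicts what we have just proved for large $s$. ∎

Choose a nonzero polynomial $\Delta_0$ such that Lemma 5 and Proposition 4 hold where $\Delta_0\ne0$. On real tensors define $\Delta=|\Delta_0|^2$.

## 4. Proof of Theorem 2

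Extend all fields and $\psi$ smoothly beyond $\bar\Omega$.

**Contact points.** Let $K\subset\bar\Omega$ be the support of a continuous function, and suppose $K$ meets $O$. Let $p$ maximize $\psi$ on $K$. Then $d\psi(p)\ne0$. Otherwise $p$ would be a strict local minimum of $\psi$, hence isolated in $K$, which is impossible.

Take coordinates centred at $p$ with
$$z_1=\psi(p)-\psi(x)+\varepsilon|x-p|^2 .$$
For small $\varepsilon$, the function $-z_1$ is strictly convex near $p$, and $z_1\ge\varepsilon|x-p|^2$ on $K$. This is the setting of Section 2.

Fix a small $t_0$, and consider an arc $\gamma_{y,\theta}$ that meets $\Omega$ and has apex close to $p$. It meets $\bar\Omega$ in a single subarc, by strict convexity of the boundary. At $t=\pm t_0$, the function $\psi$ exceeds $\psi(p)$ and is increasing away from the apex.

By strict convexity of $\psi$, the subarc extends to a maximal ray in $O$ of uniformly bounded length, and the added parts avoid $K$. The time this ray spends in $K$ tends to zero as the apex tends to $p$.

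We now prove a slightly stronger form of Theorem 2. Let $\tilde\Phi$ denote the flow of $\tilde a$ over the open set where $\tilde a$ is admissible.

**Proposition 6.** *Theorem 2 remains true for an arbitrary smooth $\tilde a$, with the lens hypothesis replaced by:*

**(L)** *for each maximal $a$-ray $Z(t)$, $0\le t\le T$, in $O$, we have $\tilde\Phi_T(Z(0))=Z(T)$ whenever the left side is defined.*

**Proof.** Let $r=\tilde a-a$, and suppose that $K=\operatorname{supp}r$ meets $O$. Take a contact point $p$.

The field $r$ vanishes on $\bar\Omega\cap\{\psi\ge\psi(p)\}$. At boundary points this is assumed, and interior points are limits of points where $\psi>\psi(p)$. So $\tilde a$ is admissible near this compact set.

Let $X,\tilde X$ be the two Hamiltonian vector fields. Along the maximal rays just described, $\int|X-\tilde X|\,dt\to0$ as the apex tends to $p$. By Gronwall's inequality, the left side in (L) is defined for all apexes near $p$.

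Measure Hamiltonian time $s$ from the apex, and let $[s_1,s_2]$ parametrize the subarc in $\bar\Omega$. The flows agree on the rest of the maximal ray. So (L) gives $\tilde\Phi_{-s_2}Z(s_2)=\tilde\Phi_{-s_1}Z(s_1)$. Differentiating $\tilde\Phi_{-s}Z(s)$ yields the Stefanov–Uhlmann identity
$$\int_{s_1}^{s_2}D\tilde\Phi_{-s}(Z(s))\,(\tilde X-X)(Z(s))\,ds=0 .\tag{4.1}$$

As in [Z1], near $p$ write $G_{\tilde a}-G_a=E(x,\xi)\,r(x)$, where $E=\int_0^1(\partial G/\partial a)(a+\lambda r,\xi)\,d\lambda$. Then
$$2(\tilde X-X)=\bigl((\partial_\xi E)r,\;-(\partial_xE)r-E\,\partial_xr\bigr).$$
The function $u=1_\Omega r$ is Lipschitz near $p$, and (4.1) says that $Ju=0$ for a transform of order $m=1$.

Since $r(p)=0$, first-order perturbation theory gives $E(p,\xi)b=F_b(\xi,q(\xi))$. Hence $W(v,\zeta)b$ is an invertible smooth matrix function of $v$ applied to
$$\bigl(0,\;\zeta\,F_b(\xi,q(\xi))\bigr),\qquad v=\tfrac12\partial_\xi G(\xi).$$
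The map $\xi\mapsto v$ is a real analytic diffeomorphism. Its complexification identifies the plane $\zeta\cdot v=0$ locally with $\mathcal C_\zeta^\circ$. So (R0) and (R1) imply (F).

Theorem 3 gives $r=0$ in $\Omega$ near $p$. This contradicts $p\in K$. ∎

## 5. Proof of Theorem 1

After adding a constant to the convex function, we have $O=\bar\Omega$.

### Step 1. The boundary values agree

Fix a boundary point with inward normal $\nu$, and freeze both media there. Write $\xi=\eta+\lambda\nu$ with $\eta\perp\nu$.

We first show that the sextic $\lambda\mapsto P(\eta+\lambda\nu,\mu)$ has monodromy group $S_6$ over $(\eta,\mu)\in\mathbb C^3$. Its leading coefficient is a nonzero constant. The group is transitive by Lemma 5(b). The discriminant locus $\mathcal B$ is the image of $\mathcal C_\nu$, so it is irreducible by (R0).

The real points with $\eta\ne0$ and $\mu=\min_\lambda G_a(\eta+\lambda\nu)$ are Zariski dense in $\mathcal B$. Choose one outside the image of $\mathcal C_\nu\setminus\mathcal C^\circ_\nu$. The minimizer $\lambda$ is a double root.

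Each of the two lower eigenvalues is below $\mu$ at the minimizer and tends to infinity as $\lambda\to\pm\infty$. This gives four more roots. They are distinct, since a coincidence would give a point of $\mathcal C_\nu\setminus\mathcal C_\nu^\circ$. So there are five distinct roots at a generic point of $\mathcal B$.

Small loops around $\mathcal B$ generate the fundamental group of its complement. The monodromy group is therefore transitive and generated by transpositions, so it is $S_6$.

Define $\Theta(\xi)q=c(\xi\odot q)\nu$, so that $\Theta(\nu)=\rho\Gamma_a(\nu)>0$. Consider solutions of the frozen system proportional to $e^{st+i\eta\cdot x}$, and put $\mu=-s^2$. Their displacement and traction satisfy a first-order system in the normal variable. Its $6\times6$ Stroh matrix $N(\eta,\mu)$ is polynomial. The eigenvalues of $N$ are the six roots $\lambda$, and its eigenvectors are $(q,\Theta(\xi)q)$ with $\Gamma_a(\xi)q=\mu q$.

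By the Laplace transform, $\Lambda_{c,\rho}$ determines the Dirichlet-to-Neumann map of $-\operatorname{div}(c\nabla\,\cdot)+s^2\rho$ for $s>0$. This system is elliptic with parameter $s$, and the principal symbol of that map is the Dirichlet-to-Neumann matrix of the frozen half-line problem. So for real $\eta$ and $\mu<0$, the spectral subspaces of $N$ and $\tilde N$ for $\operatorname{Im}\lambda>0$ coincide.

Let $\Pi_j$ be the spectral projections of $N$. We conclude that $\Pi_i\tilde N\Pi_j=0$ when $\operatorname{Im}\lambda_i<0<\operatorname{Im}\lambda_j$. By analytic continuation and the monodromy, this holds for all $i\ne j$. Thus, generically, each eigenvector of $N$ is an eigenvector of $\tilde N$. This means that for generic $(\xi,q)$ on $S$ there is $\tilde\lambda$ with
$$\tilde\Theta(\eta+\tilde\lambda\nu)q=\Theta(\xi)q,\qquad \Gamma_{\tilde a}(\eta+\tilde\lambda\nu)q=\Gamma_a(\xi)q .$$

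The first equation reads $M(\xi)q=\tilde\lambda q$, where $M(\xi)=\tilde\Theta(\nu)^{-1}(\Theta(\xi)-\tilde\Theta(\eta))$ is linear in $\xi$. The components of $M(\xi)q\times q$ have bidegree $(1,2)$, so they vanish identically by Lemma 5(a). Hence $M(\xi)=m(\xi)I$ for a real linear form $m$, and $m(\nu)>0$.

Put $B\xi=\eta+m(\xi)\nu$. The second equation gives $F_{\tilde a}(B\xi,q)=F_a(\xi,q)$ identically. The map $B$ has positive determinant and fixes a plane pointwise. For real $\xi\neq0$ in that plane, the symmetry of both forms gives
$$F_{\tilde a}(\xi,Bq)=F_a(\xi,q)=F_{\tilde a}(\xi,q).$$
So $B$ preserves a positive definite quadratic form, and therefore $B=I$. It follows that $\tilde a=a$ and $\tilde\Theta(\nu)=\Theta(\nu)$. Hence also $\tilde\rho=\rho$ at the boundary point.

### Step 2. The normalized tensors agree

We verify (L). Let $Z(t)$, $0\le t\le T$, be a maximal ray. It meets $\partial\Omega$ only at its ends, and does so transversally. Suppose $\tilde Z(t)=\tilde\Phi_tZ(0)$ exists on $[0,T]$. Extend both rays slightly in time.

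Take Gaussian beams $U_h,V_h$ of frequency $1/h$ for the two media, supported in thin tubes about $Z$ and $\tilde Z$. They solve the respective equations modulo $O(h^\infty)$. This standard construction (cf. [Ra]) requires only that the eigenvalue be simple along the ray.

Let $u,\tilde u$ be the exact solutions in $\Omega$ for the two media that are initially at rest and have the boundary values of $U_h$. Then $u=U_h+O(h^\infty)$. Since the Dirichlet-to-Neumann maps agree, $u$ and $\tilde u$ have the same traction, and hence the same energy at each time. In particular, by Korn's inequality, $\tilde u$ is $O(h^\infty)$ in the energy space once the beam has left $\bar\Omega$.

Let $t_1>0$ be a time at which $V_h$ vanishes in $\Omega$ or $\tilde u$ is $O(h^\infty)$. With $\mathcal N,\tilde{\mathcal N}$ the traction operators, Green's formula for $\tilde u$ and $V_h$ gives
$$\int_{t<t_1}\int_{\partial\Omega}\bigl(\mathcal NU_h\cdot\overline{V_h}-U_h\cdot\overline{\tilde{\mathcal N}V_h}\bigr)=O(h^\infty).\tag{5.1}$$

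At the entry point the two beams have the same covector and polarization, by Step 1. The phase in (5.1) is stationary there, with positive definite imaginary Hessian. The leading amplitude is a nonzero multiple of $h^{-1}\rho\,\partial_\nu G\ne0$. So the entry point contributes a term of exact order $h^{1/2}$. Only the exit point of $Z$ can cancel it.

If $\tilde Z(t_1)$ lay outside $\bar\Omega$ for some $t_1\in(0,T)$, this would contradict (5.1). So $\tilde Z$ stays over $\bar\Omega$.

Now take $t_1$ slightly larger than $T$. By nonstationary phase, cancellation forces $\tilde Z(T)$ and $Z(T)$ to have the same base point and tangential part. Exactly two covectors on $\{G=1\}$ have this tangential part, one incoming and one outgoing. Since $\tilde Z$ arrives from within $\bar\Omega$, it is not incoming. Thus $\tilde Z(T)=Z(T)$.

Proposition 6 now gives $\tilde a=a$ on $\bar\Omega$.

### Step 3. The densities agree to infinite order at the boundary

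We use the argument of Kohn–Vogelius [KV]. Suppose $\tilde\rho-\rho$ is not flat at $\partial\Omega$. After exchanging the media if necessary, $\tilde\rho-\rho\ge c_1\operatorname{dist}(\cdot,\partial\Omega)^k$ in a neighbourhood $V$ of some boundary point $x_0$, with $c_1>0$.

Let $u_n,\tilde u_n$ solve the two elliptic systems of Step 1 with $s=1$ and boundary value $e^{iny_1}\chi(y)$. Here $y$ denotes boundary coordinates, and $\chi$ is a smooth vector function compactly supported in $V$ with $\chi(x_0)\ne0$. Put $e(u)=a(\nabla u,\nabla\bar u)+|u|^2$. Equality of the boundary maps and the Dirichlet principle give
$$\int\tilde\rho\,e(\tilde u_n)=\int\rho\,e(u_n)\le\int\rho\,e(\tilde u_n).$$

The Poisson kernel is smooth off the diagonal, so $e(\tilde u_n)=O(n^{-\infty})$ outside $V$. Elliptic regularity gives $\|\tilde u_n\|_{C^1}\le Cn^l$ for some $l$. Hence $|\tilde u_n|$ is bounded below within distance $c_2n^{-l}$ of $x_0$, and
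$$\int(\tilde\rho-\rho)\,e(\tilde u_n)\ge c_3n^{-l(k+3)}-O(n^{-\infty})>0$$
for large $n$. This is a contradiction.

We can therefore extend the media smoothly to $\mathbb R^3$, constant near infinity, with the same $a$ and with $\rho=\tilde\rho$ outside $\Omega$.

Waves with the same initial data supported outside $\bar\Omega$ then agree outside $\bar\Omega$. Indeed, replace the first wave inside $\Omega$ by the solution for the second medium with the same boundary values. The tractions match, so the result is the second wave. By continuity this also holds for distributional data.

### Step 4. The densities agree

As in Rachele's isotropic argument [R], the density appears in the second term of the qP amplitude. Put $\varphi=\frac12\log\rho$, and denote its derivatives by subscripts. Then $\rho^{1/2}u$ is annihilated by $\partial_t^2+L$, where
$$L_{ik}=-(\partial_j+\varphi_j)\,a_{ijkl}\,(\partial_l-\varphi_l).$$
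In the left symbol of $L$, the first-order term that depends on $\varphi$ is the antisymmetric matrix $B_{\nabla\varphi}$, where
$$p\cdot B_\zeta q=i\,[\,a(\xi\odot p,\zeta\odot q)-a(\zeta\odot p,\xi\odot q)\,].$$
Second derivatives of $\varphi$ occur only in the zeroth-order term $a_{ijkl}\varphi_{jl}$.

Following Taylor [T], we decouple the qP mode near a ray. We solve $LU\equiv UH$ modulo smoothing operators, where $U$ is a column and $H$ is scalar, with symbols
$$U\sim q+u_{-1}+\cdots,\qquad H\sim G+h_1+h_0+\cdots,\qquad q\cdot u_{-j}=0 .$$
At each order, the component along $q$ determines the next term of $H$. The remaining components determine the next term of $U$. Let $\mathcal R$ be $(\Gamma-G)^{-1}$ on $q^\perp$ and zero on $q$.

Since $q\cdot B_{\nabla\varphi}q=0$, the equation of order one shows that $h_1$ is independent of $\varphi$, and that
$$u_{-1}=-\mathcal RB_{\nabla\varphi}q+(\text{terms independent of }\varphi).$$
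The equation of order zero gives
$$h_0=a_{ijkl}q_iq_k\varphi_{jl}-i\,q\cdot\partial_{\xi_j}\Gamma\;\partial_{x_j}u_{-1}+(\text{a smooth function of }x,\xi,\nabla\varphi).$$
Replace $\varphi_{jl}$ by $\zeta_j\zeta_l$ and use $q'=-\mathcal R\,\partial_\zeta\Gamma\,q$. The part of $h_0$ containing second derivatives of $\varphi$ becomes
$$a(\zeta\odot q,\zeta\odot q)-i\,q'\cdot B_\zeta q=w_a(\xi,\zeta).$$
Thus $\tilde h_0-h_0$ is a second-order linear differential expression in $\tilde\varphi-\varphi$, with smooth coefficients and principal weight $w_a$.

Take a maximal ray and extend it slightly to $Z(t)$, $0\le t\le T$, with both ends outside $\bar\Omega$. Let $K,\tilde K$ be square roots of $H,\tilde H$ microlocally near it. Extend them to global operators with the same real principal symbol, differing by an operator of order $-1$. Near the ray, $\tilde K-K$ has principal symbol $(\tilde h_0-h_0)/(2\sqrt G)$.

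Choose a compactly supported distribution $g$ with $WF(g)=\mathbb R_+Z(0)$. The distributions $Ue^{-itK}g$ and $\tilde Ue^{-it\tilde K}g$ solve the two wave equations modulo smooth errors. The symbols constructed for the two media agree outside $\bar\Omega$. So, modulo smooth functions, these waves have the same initial data, supported outside $\bar\Omega$.

By Step 3 they agree modulo smooth functions near the base point of $Z(T)$. Since $U$ has injective principal symbol, $Qg$ is smooth, where
$$Q=e^{iTK}e^{-iT\tilde K}-I .$$
By Duhamel's formula and Egorov's theorem, $Q$ is pseudodifferential of order $-1$. Its principal symbol at $Z(0)$ is $-\frac i2\int_0^T(\tilde h_0-h_0)(Z(t))\,dt$. As $Q$ cannot be elliptic there,
$$\int_0^T(\tilde h_0-h_0)(Z(t))\,dt=0\quad\text{for every maximal ray.}$$

Suppose $\tilde\varphi\ne\varphi$, and take a contact point $p$ of the support of $\tilde\varphi-\varphi$, as in Section 4. The last identity says that $J(\tilde\varphi-\varphi)=0$ near $p$, for a transform of order $m=2$. Its principal weight is a positive multiple of $w_a$, so (R0) and (R2) give (F).

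Theorem 3 shows that $\tilde\varphi=\varphi$ near $p$, a contradiction. Hence $\tilde\rho=\rho$, and $\tilde c=\tilde\rho\,\tilde a=c$. ∎

## References

- [CNO] C. Cârstea, G. Nakamura, L. Oksanen, *Uniqueness for the inverse boundary value problem of piecewise homogeneous anisotropic elasticity in the time domain*, arXiv:1903.01178.
- [HILV] M. de Hoop, J. Ilmavirta, M. Lassas, A. Várilly-Alvarado, *Reconstruction of anisotropic stiffness tensors from partial data around one polarization*, arXiv:2307.03312.
- [HNZ] M. de Hoop, G. Nakamura, J. Zhai, *Unique recovery of piecewise analytic density and stiffness tensor from the elastic-wave Dirichlet-to-Neumann map*, arXiv:1803.01091.
- [HUV] M. de Hoop, G. Uhlmann, A. Vasy, *Recovery of material parameters in transversely isotropic media*, arXiv:1902.09394.
- [IS] J. Ilmavirta, H. Schlüter, *Gauge freedoms in the anisotropic elastic Dirichlet-to-Neumann map*, arXiv:2309.15666.
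- [ISaS] J. Ilmavirta, T. Saksala, H. Schlüter, *Travel time tomography for elliptically anisotropic elastic planar media*, arXiv:2610.13747.
- [ISSW] J. Ilmavirta, M. Salo, H. Schlüter, D. Windisch, *Boundary determination from the anisotropic elastic Dirichlet-to-Neumann map*, arXiv:2611.04856.
- [KV] R. Kohn, M. Vogelius, *Determining conductivity by boundary measurements*, Comm. Pure Appl. Math. 37 (1984).
- [PSUZ] G. Paternain, M. Salo, G. Uhlmann, H. Zhou, *The geodesic X-ray transform with matrix weights*, arXiv:1605.07894.
- [R] L. Rachele, *Uniqueness of the density in an inverse problem for isotropic elastodynamics*, Trans. Amer. Math. Soc. 355 (2003).
- [Ra] J. Ralston, *Gaussian beams and the propagation of singularities*, MAA Stud. Math. 23 (1982).
- [SU] P. Stefanov, G. Uhlmann, *Rigidity for metrics with the same lengths of geodesics*, Math. Res. Lett. 5 (1998).
- [SUV] P. Stefanov, G. Uhlmann, A. Vasy, *Local recovery of the compressional and shear speeds from the hyperbolic DN map*, Inverse Problems 34 (2018).
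- [T] M. Taylor, *Reflection of singularities of solutions to systems of differential equations*, Comm. Pure Appl. Math. 28 (1975).
- [UV] G. Uhlmann, A. Vasy, *The inverse problem for the local geodesic ray transform*, Invent. Math. 205 (2016).
- [Zh] J. Zhai, *Determination of the density in the linear elastic wave equation*, 2025.
- [Z1] Y. Zou, *Partial global recovery in the elastic travel time tomography problem for transversely isotropic media*, arXiv:1910.01052.
- [Z2] Y. Zou, *Microlocal methods for the elastic travel time tomography problem for transversely isotropic media*, arXiv:2112.14455.
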